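# Eigenvalues of arbitrary polynomials in independent random Toeplitz and Hankel matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bose, Hazra and Saha proved that the normalized trace of every polynomial in independent random Toeplitz or Hankel matrices converges. We prove that the whole eigenvalue distribution of every such polynomial converges, self-adjoint or not, provided the entries satisfy a mild small-ball condition. The limit is the Brown measure of an explicit operator. In particular, the non-symmetric random Toeplitz matrix has a limiting eigenvalue distribution. The main step is a polynomial lower bound for the least singular value of linear pencils in these matrices.

## 1. Introduction

Let $X=(X_1,\dots,X_m)$ be $n\times n$ matrices, each of one of the forms
$$
n^{-1/2}(\xi_{|j-k|}),\qquad n^{-1/2}(\xi_{j+k}),\qquad n^{-1/2}(\xi_{j-k}),\qquad 0\le j,k<n .
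$$
These are the symmetric Toeplitz, Hankel and non-symmetric Toeplitz patterns, and they may be mixed. The *inputs* $\xi$ are real and independent, also across matrices. Their laws may depend on the index and on $n$. For constants $K\ge1$ and $\gamma,\theta\in(0,1]$, consider the following hypotheses on all inputs.

- **(M)** $\mathbb E\xi=0$, $\mathbb E\xi^2=1$ and $\mathbb E|\xi|^{2+\gamma}\le K$.
- **(M∞)** (M) holds and the moments of each order are uniformly bounded. This is the moment condition of [5].
- **(S)** $\sup_a\mathbb P(|\xi-a|\le t)\le n^Kt^\theta$ for all $t>0$.

Condition (S) holds for bounded densities and for Hölder distribution functions. It also holds for arbitrary inputs after adding independent uniform noise of size, say, $n^{-100}$.

### 1.1 Previous results

Bryc, Dembo and Jiang [8] proved that a single symmetric Toeplitz or Hankel matrix has a limiting eigenvalue distribution. Hammond and Miller [13] independently treated the Toeplitz case. Bose, Hazra and Saha [5, Proposition 1] proved under (M∞) that $n^{-1}\operatorname{Tr}P(X)$ converges almost surely for every polynomial $P$ in independent symmetric matrices of one pattern. This was extended to mixed patterns in [2] and to non-symmetric matrices with correlated inputs in [1]. See [6] for a recent treatment.

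These are results about moments. They do not determine the eigenvalues of a non-normal $P(X)$. For example, the nilpotent shift and the cyclic shift have the same limiting $*$-moments but different limiting eigenvalue distributions.

The paper [5] considers five patterns. For the two circulant patterns the eigenvalues of $P(X)$ are explicit, because the Fourier transform reduces the matrices to blocks of size at most two. The Wigner pattern was treated in 2026. After work on Ginibre polynomials by Cook, Guionnet and Husson [10] and Han [14], Collins, Kitagawa, Miyagawa, Yuan and Zhong [9] proved eigenvalue convergence for all GUE polynomials. Han [15] then proved convergence in probability for Wigner matrices with bounded densities and $2+\gamma$ moments. These ensembles have order $n^2$ independent entries.

Toeplitz and Hankel matrices have only $O(n)$ independent entries. To my knowledge, eigenvalue convergence was unknown even for one Gaussian non-symmetric Toeplitz matrix, or for the product of two independent Hankel matrices.

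### 1.2 The limit operators

Let $d_i(j)$, for $1\le i\le m$ and $j\in\mathbb Z$, be independent circular complex Gaussians with $\mathbb E|d_i(j)|^2=2$. On $\ell^2(\mathbb Z)$ let $D_i=\operatorname{diag}(d_i(j))$ and let $S$ be the shift. The bounded shift-covariant random operators form a von Neumann algebra $\mathcal N$ with trace $a\mapsto\mathbb E\,a_{00}$.

Let $\chi$ be the indicator of the arc $\{e^{\mathrm i t}:0\le t<\pi\}$. Put $e=\chi(S)$ and $t_i=eD_ie$. According as $X_i$ is symmetric Toeplitz, Hankel or non-symmetric Toeplitz, set
$$
x_i=\frac1{\sqrt2}\begin{pmatrix}t_i+t_i^*&0\\0&t_i+t_i^*\end{pmatrix},\qquad
\begin{pmatrix}0&t_i^*\\t_i&0\end{pmatrix},\qquad\text{or}\qquad
\begin{pmatrix}t_i&0\\0&t_i^*\end{pmatrix}.
$$
These operators lie in $L^q(M_2(e\mathcal Ne),\tau)$ for all $q<\infty$, where $\tau$ always denotes a normalized trace. They realize the joint limit of [5]; see the end of Section 3.

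We use the following facts from Haagerup and Schultz [12]. On affiliated operators with $\tau\log^+|a|<\infty$, the Fuglede–Kadison determinant $\Delta(a)=\exp\tau\log|a|$ is multiplicative. Each such $a$ has a Brown measure. This is the unique probability measure $\mu_a$ on $\mathbb C$ that integrates $\log^+|\lambda|$ and satisfies
$$
\log\Delta(a-z)=\int\log|\lambda-z|\,d\mu_a(\lambda)\qquad(z\in\mathbb C).
$$
For a matrix, $\mu_a$ is the empirical eigenvalue distribution.

### 1.3 New results

**Theorem 1.** Assume (M) and (S). Let $P$ be any noncommutative polynomial in $m$ variables and their adjoints, with coefficients in $M_d(\mathbb C)$.

(a) For every $z\notin\operatorname{spec}P(0)$,
$$
\frac1{dn}\log|\det(P(X)-z)|\longrightarrow\log\Delta(P(x)-z)\in[-\infty,\infty)
$$
in probability.

(b) $\mu_{P(X)}\to\mu_{P(x)}$ weakly, in probability.

Under (M∞) and (S), both limits hold almost surely.

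A *pencil* is a polynomial $\ell(X)=A_0\otimes I+\sum_i(A_i\otimes X_i+A_i'\otimes X_i^*)$ with fixed square complex coefficient matrices.

**Theorem 2.** Assume (S) and $\mathbb E\xi^2\le n^K$; the inputs need not be centered. Let $\ell$ be a pencil with $A_0$ invertible. For every $D>0$ there is $C$ such that, for large $n$,
$$
\mathbb P\big(\|\ell(X)^{-1}\|\le n^C\big)\ge1-n^{-D}.
$$

Theorem 1 thus upgrades the Toeplitz and Hankel cases of [5] from traces to eigenvalues and determinants. The one additional hypothesis is (S). Discrete inputs without any smoothing are not covered.

The circulant embedding behind the limit model is used by Sen and Virág [17]. The factorization in Section 2.2 is a block version of the Riemann–Hilbert formulation of Toeplitz matrices in Deift [11]. Reduction to irreducible pencils, doubling of coefficients and logarithmic derivatives of determinants also appear in [14, 15]. The main new ingredient is Lemma 5. It uses Lie brackets, in the spirit of Hörmander's condition, to compensate for the small number of random directions.

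### 1.4 A doubling identity

Let $J$ be the $n\times n$ flip matrix. Write $X_i=T_i$ in the Toeplitz cases and $X_i=JT_i$ in the Hankel case. Then $T_i$ is a real Toeplitz matrix and $JT_iJ=T_i^*$. Let $X^-$ be $X$ with all Hankel matrices negated. Conjugating first by $2^{-1/2}\begin{pmatrix}I&I\\I&-I\end{pmatrix}$ and then by $I\oplus J$ gives, simultaneously for all $i$,
$$
X_i\oplus X_i^-\cong\begin{pmatrix}T_i&0\\0&T_i^*\end{pmatrix}\ \text{(Toeplitz)},\qquad
X_i\oplus X_i^-\cong\begin{pmatrix}0&T_i^*\\T_i&0\end{pmatrix}\ \text{(Hankel)}.\tag{1}
$$

## 2. Proof of Theorem 2

In this section $n$ is large, and $a\lesssim b$ means $a\le n^Cb$ with $C$ depending only on $\ell,K,\theta,D$. We write $\tilde O(b)$ for an object of norm $\lesssim b$. The traces $\operatorname{tr}$ and $\operatorname{Tr}$ are unnormalized.

We measure Laurent polynomials in $\omega$ by the $\ell^2$ norm of their coefficients. In degree $O(n)$ this is equivalent, up to powers of $n$, to the supremum norm on $|\omega|=1$. In such degree, telescoping the coefficients gives
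$$
\|g\|\lesssim\|(\omega^2-1)g\|.\tag{2}
$$

Call an event *likely* if its probability is $1-O(n^{-D-1})$. We intersect only boundedly many likely events. By Markov's inequality it is likely that all inputs are $\tilde O(1)$, and we work on this event.

**Lemma 3.** Fix $c$ and a deterministic family of at most $n^c$ complex rational functions of the inputs, with numerators and denominators of degree at most $n^c$. It is likely that every $R$ in the family is finite and satisfies $|\partial R/\partial\xi|\le n^C|R|$ for every input $\xi$. The exponent $C$ does not depend on the coefficients of these functions.

*Proof.* By (S) the inputs have no atoms, so nonzero polynomials are almost surely nonzero. Discard the functions $R\equiv0$ and condition on all inputs except $\xi$. Then
$$
|\partial_\xi R/R|\le\sum_\lambda|\xi-\lambda|^{-1},
$$
where $\lambda$ runs over at most $2n^c$ zeros and poles. The probability that $\xi$ is within $t$ of one of them is at most $2n^{c+K}t^\theta$. Take $t$ to be a sufficiently negative power of $n$ and use a union bound. ∎

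### 2.1 Reductions

For a Laurent polynomial $g$, put $T(g)=(\hat g(j-k))_{0\le j,k<n}$, and write $T_i=T(g_i)$. Using auxiliary independent inputs, uniform on $[0,1]$, give $g_i$ random coefficients also for $n\le|k|\le2n$. Keep $g_i(1/\omega)=g_i(\omega)$ in the symmetric Toeplitz case. This does not change $T_i$.

Apply (1), split each $g_i$ into its even and odd parts under $\omega\mapsto1/\omega$, and discard the parts that vanish identically. After multiplying by the inverse of the constant coefficient, it suffices to treat
$$
L=I-\sum_iB_i\otimes T(f_i),\qquad f_i(1/\omega)=\epsilon_if_i(\omega),\quad\epsilon_i=\pm1 .
$$
Suppose that $h=\tilde O(1)$ has powers in $[-2n,2n]$ and $h(1/\omega)=\epsilon_ih(\omega)$. Then there is a complex linear combination $\delta=\delta_{i,h}$ of the derivatives $\partial/\partial\xi$, with coefficients $\tilde O(1)$, such that
$$
\delta f_i=h,\qquad\delta f_j=0\quad(j\ne i).\tag{3}
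$$

In a suitable basis the $B_i$ are block triangular with irreducible diagonal blocks. By back substitution it suffices to treat one diagonal block. A zero block is trivial. Otherwise, by Burnside's theorem, the nonempty words in the $B_i$ span the full matrix algebra.

Finally, replace $B_i$ by $B_i\oplus\epsilon_iB_i$, and let $r$ be the size of these matrices. The old $L$ is a direct summand of the new one. The swap $\Sigma$ of the two summands satisfies
$$
\Sigma B_i\Sigma=\epsilon_iB_i.\tag{4}
$$

Let $\mathfrak g\subset M_{2r}(\mathbb C)$ be the Lie algebra generated by the spaces $\mathfrak{sl}_2\otimes B_i$. It does not depend on $n$. For each $k\ge2$, products of $k$ elements of $\mathfrak{sl}_2$ span $M_2$. Hence on each of the two summands, $\mathfrak g$ generates the full associative matrix algebra.

An irreducible Lie algebra of traceless matrices is semisimple [16, §19.1]. So the radical of $\mathfrak g$ vanishes on both summands, and $\mathfrak g$ is semisimple. Consequently the form $\operatorname{tr}(ab)$ is nondegenerate on $\mathfrak g$ [16, §6.2], and $M_{2r}=\mathfrak g\oplus\mathfrak g^\perp$.

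### 2.2 A factorization

The polynomial $\det L$ equals $1$ when all inputs vanish, so $L$ is almost surely invertible. Put $F=\sum_if_iB_i$ and
$$
\alpha=\begin{pmatrix}I_r\\ \omega^{-n}I_r\end{pmatrix},\qquad
\beta=\begin{pmatrix}I_r&-\omega^nI_r\end{pmatrix},\qquad
N_i=\alpha B_i\beta=\begin{pmatrix}1&-\omega^n\\ \omega^{-n}&-1\end{pmatrix}\otimes B_i .
$$
The coefficients of $\omega^{-n},1,\omega^n$ in the $N_i$ generate $\mathfrak g$. Since $\beta\alpha=0$, we have $N_iN_j=0$. Set
$$
V=I-\alpha F\beta=\exp\Big(-\sum_if_iN_i\Big).
$$
Then $\det V=1$, $V$ commutes with each $N_i$, and $\operatorname{Ad}V:a\mapsto VaV^{-1}$ preserves $\mathfrak g$ and $\mathfrak g^\perp$.

Let $\Pi_+$, $\Pi_-$ and $\Pi$ project Laurent polynomials onto the powers in $[0,\infty)$, $(-\infty,0)$ and $[0,n)$, respectively. Then $\Pi=\beta\Pi_+\alpha$, and $L$ is the restriction of $I-\Pi F$ to the range of $\Pi$. Write $\dot g=\omega\,dg/d\omega$. Letting operators act on columns, define
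$$
u=\beta+L^{-1}\Pi(F\beta),\qquad\Phi_\pm=I\pm\Pi_\pm(\alpha Fu).
$$
The powers of $u$, $\Phi_+$ and $\Phi_-$ lie in $[0,n]$, $[0,3n]$ and $[-3n,0]$, respectively.

**Lemma 4.**

(i) $\beta\Phi_+=u$, $\Phi_-=V\Phi_+$, and $\Phi_\pm$ have determinant $1$ on each summand. The polynomial $v:=\Phi_+^{-1}\alpha=\Phi_-^{-1}\alpha$ has powers in $[-n,0]$.

(ii) $L^{-1}\Pi=u\Pi_+v$ as operators.

(iii) For $k\in\mathbb Z$, the trace $\operatorname{Tr}\big(L^{-1}(B_i\otimes T(\omega^k))\big)$ is the coefficient of $\omega^{-k}$ in
$$
n\operatorname{tr}B_i-\operatorname{tr}(N_i\dot\Phi_+\Phi_+^{-1}).
$$

(iv) $\dot\Phi_\pm\Phi_\pm^{-1}$ takes values in $\mathfrak g$, and so does $\Phi_\pm a\Phi_\pm^{-1}$ for every $a\in\mathfrak g$.

*Proof.* (i) The definition of $u$ gives $u=\beta+\Pi(Fu)=\beta\Phi_+$. Hence $V\Phi_+=\Phi_+-\alpha Fu=\Phi_-$. On each summand, $\det\Phi_+=\det\Phi_-$ is a polynomial both in $\omega$ and in $\omega^{-1}$, with constant term $1$. It therefore equals $1$, and $\Phi_\pm^{-1}$ are the adjugates of $\Phi_\pm$. The assertion about $v$ follows from $V\alpha=\alpha$.

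(ii) For a vector Laurent polynomial $g$, put $y=\Phi_+\Pi_+(vg)$. Since $\Phi_-\Pi_-(vg)$ has only negative powers,
$$
y-\Pi_+(\alpha F\beta y)=\Pi_+(Vy)=\Pi_+\big(\Phi_-\Pi_+(vg)\big)=\Pi_+(\alpha g).
$$
Multiplying by $\beta$ gives $\beta y-\Pi F\beta y=\Pi g$. So $\beta y$ lies in the range of $\Pi$ and equals $L^{-1}\Pi g$.

(iii) For matrix Laurent polynomials $a,b$, the trace of the finite-rank operator $a[\Pi_+,b]$ is the constant term of $\operatorname{tr}(a\dot b)$. It suffices to check this on monomials. Since $uv=0$, (ii) shows that the required trace is $\operatorname{Tr}(\omega^kB_iu[\Pi_+,v])$. Now use
$$
u\dot v=\beta\dot\alpha-\beta\dot\Phi_+\Phi_+^{-1}\alpha,\qquad\beta\dot\alpha=nI_r.
$$

(iv) Let $(s_+,s_-)$ be either pair. Then $s_--\operatorname{Ad}V\,s_+$ equals $\dot VV^{-1}$ or $0$, so it is $\mathfrak g$-valued. The constant term of $s_-$ also lies in $\mathfrak g$. The $\mathfrak g^\perp$-components $p_\pm$ of $s_\pm$ therefore satisfy
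$$
\Phi_+^{-1}p_+\Phi_+=\Phi_-^{-1}p_-\Phi_-.
$$
The left side has only nonnegative powers and the right side only negative powers. Both vanish. ∎

### 2.3 The key estimate

For $j\ge0$, let $W_j$ be the space of pairs $s=(s_+,s_-)$ of $\mathfrak g$-valued Laurent polynomials, where $s_+$ has powers in $[0,(6r+4j)n]$ and $s_-$ has powers in $[-(6r+4j)n,\,2j]$. The pairs in Lemma 4(iv) belong to $W_0$. Define the linear map
$$
Ms=\Big(s_--\operatorname{Ad}V\,s_+,\ \big(\operatorname{tr}(N_is_+)\big)_i\Big).
$$

**Lemma 5.** It is likely that $\|s\|\lesssim\|Ms\|$ for all $s\in W_0$.

*Proof.* Let $\sigma=n^{-B}$, with $B$ to be chosen last. No implicit exponent in Steps 1–4 depends on $B$. Call $s$ *null* if $\|s\|\lesssim1$ and $\|Ms\|\lesssim\sigma$. The exponents in this definition will increase a bounded number of times. Starting from one null pair of norm one, we construct more than $\dim\mathfrak g$ null pairs whose values at some point are linearly independent.

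**Step 1: differentiating null pairs.** For $j\le\dim\mathfrak g$, let $Z:s\mapsto(\sigma s,Ms)$ on $W_j$. Let $Q=Z(Z^*Z)^{-1}Z^*$ be the orthogonal projection onto its range. The matrix $Z$ has dimensions $O(n)$, and its entries have degree at most two in the real inputs. So the entries of $Q$ are rational functions of degree $O(n)$, bounded by $1$. By Lemma 3 it is likely that $\|\partial Q/\partial\xi\|\lesssim1$ for all inputs and all these $j$. Fix such a sample point. The rest of the proof is deterministic.

Let $s\in W_j$ be null and let $\delta=\delta_{i,h}$. Freeze the vector $y=Zs=\tilde O(\sigma)$. As the inputs vary, $Qy=(\sigma\tilde s,M\tilde s)$ for a smooth $W_j$-valued function $\tilde s$, which equals $s$ at the sample point. There $s'=\delta\tilde s$ satisfies
$$
(\sigma s',\ Ms'+(\delta M)s)=(\delta Q)y=\tilde O(\sigma).
$$
Since $(\delta V)V^{-1}=-hN_i$, this says that $\|s'\|\lesssim1$, that $\operatorname{tr}(N_ls'_+)=\tilde O(\sigma)$ for all $l$, and that
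$$
s'_--\operatorname{Ad}V\,s'_++h\,[N_i,\operatorname{Ad}V\,s_+]=\tilde O(\sigma).\tag{5}
$$

**Step 2: producing brackets.** We claim that for each null $s\in W_j$ with $j\le\dim\mathfrak g$, each $i$ and each $|\zeta|=1$, there is a null $p\in W_{j+1}$ with
$$
p_+(\zeta)=(\zeta^2-1)\,[N_i(\zeta),s_+(\zeta)].\tag{6}
$$
Apply Step 1 with
$$
h=\sum_{|k|\le2n}(\zeta^{-k}+\epsilon_i\zeta^k)\omega^k,
$$
and let $q=(\omega-\zeta)(\omega-\zeta^{-1})$. Summing the geometric series gives $qh=h_++h_-$, where $h_-$ has powers in $\{-2n,-2n+1\}$ and
$$
h_+=(\zeta\omega-1)(\omega/\zeta)^{2n+1}+\epsilon_i(\omega/\zeta-1)(\zeta\omega)^{2n+1}.
$$
Set
$$
p_+=-qs'_++h_+[N_i,s_+],\qquad p_-=-qs'_--h_-[N_i,s_-].
$$
The product $h_+N_i$ has powers in $[n+1,3n+2]$, and $h_-N_i$ has powers in $[-3n,-n+1]$. Hence $p\in W_{j+1}$.

Multiply (5) by $q$. Since $V$ commutes with $N_i$ and $\operatorname{Ad}V\,s_+=s_-+\tilde O(\sigma)$, we obtain $p_--\operatorname{Ad}V\,p_+=\tilde O(\sigma)$. Also $\operatorname{tr}(N_l[N_i,s_+])=0$, so $\operatorname{tr}(N_lp_+)=\tilde O(\sigma)$. Thus $p$ is null. Finally, $q(\zeta)=0$ and $h_+(\zeta)=\zeta^2-1$ give (6).

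**Step 3: a wedge of null pairs is not invariant.** For $a\in\mathfrak g$, let $\rho(a)$ be the derivation of $\bigwedge\mathfrak g$ that extends $\operatorname{ad}a$. Let $\iota(a)$ be contraction with the functional $\operatorname{tr}(a\,\cdot)$. Then
$$
[\rho(a),\rho(b)]=\rho([a,b]),\qquad[\rho(a),\iota(b)]=\iota([a,b]).
$$
So for $y\in\bigwedge^k\mathfrak g$, the set $\{a:\rho(a)y=0,\ \iota(a)y=0\}$ is a Lie subalgebra. If it is all of $\mathfrak g$ and $k\ge1$, then $y=0$, because the trace form is nondegenerate. In finite dimension this yields
$$
\|y\|\le C\sum_a\big(\|\rho(a)y\|+\|\iota(a)y\|\big),\tag{7}
$$
where $a$ runs over the coefficients of the $N_i$ and $C$ is independent of $n$.

Let $1\le k\le\dim\mathfrak g$, and let $s^1,\dots,s^k\in W_{k-1}$ be null. Put
$$
w_\pm=s^1_\pm\wedge\dots\wedge s^k_\pm,\qquad\lambda=\max_i\|\rho(N_i)w_+\|.
$$
We claim that
$$
\|w_+\|\lesssim\lambda+\sigma.\tag{8}
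$$
Since the pairs are null, $\iota(N_i)w_+=\tilde O(\sigma)$ and
$$
w_-=\exp\Big(-\sum_if_i\rho(N_i)\Big)w_++\tilde O(\sigma).
$$
If $a^2=0$, then $(\operatorname{ad}a)^3=0$, so $\rho(a)^{2k+1}=0$ on $\bigwedge^k\mathfrak g$. The exponential series therefore has boundedly many terms, and $w_-=w_++\tilde O(\lambda+\sigma)$.

Now $w_+$ has powers $\ge0$ and $w_-$ has powers $\le2k^2$. Hence $w_+=y+\tilde O(\lambda+\sigma)$ for a polynomial $y$ of degree at most $2k^2<n$. It follows that $\rho(N_i)y$ and $\iota(N_i)y$ are $\tilde O(\lambda+\sigma)$. In these expressions, the three coefficients of $N_i$ contribute to disjoint ranges of powers. So (7), applied to each coefficient of $y$, gives $\|y\|\lesssim\lambda+\sigma$. This proves (8).

**Step 4: enlarging the wedge.** Suppose in addition that $\|w_+\|\gtrsim1$. If $B$ is large enough, (8) gives $\lambda\gtrsim1$. By (2) there are $i$ and $|\zeta|=1$ such that, with $a=N_i(\zeta)$ and $w=w_+(\zeta)$,
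$$
|\zeta^2-1|\,\|\rho(a)w\|\gtrsim1.
$$
In particular $|\zeta^2-1|$, $\|\rho(a)w\|$ and $\|w\|$ are all $\gtrsim1$. Put
$$
\nu=\max_l\|w\wedge[a,s^l_+(\zeta)]\|\lesssim1.
$$
Each $[a,s^l_+(\zeta)]$ is within distance $\nu/\|w\|$ of the span of $s^1_+(\zeta),\dots,s^k_+(\zeta)$. Hence $\rho(a)w=cw+\tilde O(\nu)$ for a scalar $c=\tilde O(1)$. Iterating and using $\rho(a)^{2k+1}=0$ gives $|c|^{2k+1}\lesssim\nu$. Therefore
$$
1\lesssim\|\rho(a)w\|\lesssim\nu^{1/(2k+1)}+\nu,
$$
so $\nu\gtrsim1$. Step 2 now supplies a null $s^{k+1}\in W_k$ with $\|w_+\wedge s_+^{k+1}\|\gtrsim1$.

**Conclusion.** Suppose that $s^1\in W_0$ has $\|s^1\|=1$ and $\|Ms^1\|\le\sigma$. Then $\|s^1_+\|\gtrsim1$. Fix $B$ large enough for $\dim\mathfrak g$ successive applications of Step 4. They produce a nonzero wedge of $\dim\mathfrak g+1$ elements of $\mathfrak g$, which is impossible. Hence $\|s\|\le n^B\|Ms\|$ on $W_0$. ∎

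### 2.4 Bounding the inverse

Write $\Phi_-=I+\phi_1\omega^{-1}+\phi_2\omega^{-2}+\cdots$. The determinant $\det L$ and the entries of $\phi_1,\phi_2$ are rational functions of the inputs, of degree $O(n)$. We work on the event of Lemma 3 for these functions, intersected with the event of Lemma 5. Below, $\delta=\delta_{i,h}$ with $h=\omega^k+\epsilon_i\omega^{-k}$ and $|k|\le2n$.

**First we bound $\phi_1$ and $\phi_2$.** By (4), $\Sigma\otimes J$ commutes with $L$. It conjugates $B_i\otimes T(\omega^k)$ to $\epsilon_iB_i\otimes T(\omega^{-k})$. Hence
$$
2\operatorname{Tr}\big(L^{-1}(B_i\otimes T(\omega^k))\big)=\operatorname{Tr}\big(L^{-1}(B_i\otimes T(h))\big)=-\frac{\delta\det L}{\det L}=\tilde O(1).
$$
The left side vanishes for $|k|\ge n$. Take $s_\pm=\dot\Phi_\pm\Phi_\pm^{-1}$. Lemma 4(iii) gives $\operatorname{tr}(N_is_+)=\tilde O(1)$, while
$$
s_--\operatorname{Ad}V\,s_+=\dot VV^{-1}=\tilde O(1).
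$$
Lemma 5 gives $\|s\|\lesssim1$. Comparing the coefficients of $\omega^{-1}$ and $\omega^{-2}$ in $\dot\Phi_-=s_-\Phi_-$ yields $\phi_1,\phi_2=\tilde O(1)$. By Lemma 3, also $\delta\phi_1,\delta\phi_2=\tilde O(1)$.

**Next we bound $G_i:=\Phi_+^{-1}N_i\Phi_+=vB_iu$.** Its powers lie in $[-n,n]$. Differentiating $\Phi_-=V\Phi_+$ gives
$$
\Phi_-^{-1}\delta\Phi_--\Phi_+^{-1}\delta\Phi_+=-hG_i.
$$
On the left, the coefficients of $\omega^{-1}$ and $\omega^{-2}$ are $\delta\phi_1$ and $\delta\phi_2-\phi_1\delta\phi_1$. Thus
$$
\hat G_i(-l-k)+\epsilon_i\hat G_i(-l+k)=\tilde O(1)\qquad(l=1,2).
$$
This also holds for $|k|>2n$, where both terms vanish. Subtracting the relation for $(l,k)=(2,j)$ from the one for $(1,j+1)$ gives $\hat G_i(j)-\hat G_i(j-2)=\tilde O(1)$ for all $j$. By (2), $G_i=\tilde O(1)$.

**Finally we bound $\Phi_+$ and its inverse.** For $a$ in a fixed basis of $\mathfrak g$, take $s_\pm=\Phi_\pm a\Phi_\pm^{-1}$. Then
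$$
Ms=\big(0,(\operatorname{tr}(G_ia))_i\big)=\tilde O(1).
$$
Lemma 5 gives $\Phi_+a\Phi_+^{-1}=\tilde O(1)$.

Let $\Psi$ be the restriction of $\Phi_+(\omega)$ to either summand, with $|\omega|=1$. On that summand $\mathfrak g$ generates the full matrix algebra, so $\|\Psi E\Psi^{-1}\|\lesssim1$ for every matrix unit $E$. Hence $\|\Psi\|\,\|\Psi^{-1}\|\lesssim1$. Both factors are at least $1$, since $\det\Psi=1$. So both are $\lesssim1$.

It follows that $u=\beta\Phi_+$ and $v=\Phi_+^{-1}\alpha$ are $\tilde O(1)$. Lemma 4(ii) gives $\|L^{-1}\|\lesssim1$. This proves Theorem 2. ∎

## 3. Regularized determinants

For $0<\eta\le1$ put
$$
H_\eta(a)=\tfrac12\tau\log(a^*a+\eta^2)=\tau\,\varphi(a^\#),\qquad
a^\#=\begin{pmatrix}0&a\\a^*&0\end{pmatrix},\quad\varphi(t)=\log|t-\mathrm i\eta|.
$$
For bounded $a,b$ and real $t$, the $k$-th derivative of $H_\eta(a+tb)$ is
$$
(-1)^{k-1}(k-1)!\operatorname{Re}\tau\big((Rb^\#)^k\big),\qquad R=(a^\#+tb^\#-\mathrm i\eta)^{-1},\quad\|R\|\le\eta^{-1}.\tag{9}
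$$
In particular
$$
|H_\eta(a)-H_\eta(b)|\le\eta^{-1}\|a-b\|_2,\tag{10}
$$
and truncation extends (10) to $a,b\in L^2(\tau)$.

**Proposition 6.** Under (M), for every pencil $\ell$ and every $0<\eta\le1$,
$$
\big\|H_\eta(\ell(X))-H_\eta(\ell(x))\big\|_{L^q(\mathbb P)}\le C_q\,\eta^{-3}n^{-\gamma/20}
$$
for $q=2$. Under (M∞) this holds for every finite $q\ge2$.

*Proof.* Let $Y=H_\eta(\ell(X))$. Enumerate the $O(n)$ inputs and write
$$
\ell(X)^\#=E_0+n^{-1/2}\sum_{a\ge1}\xi_aE_a.
$$
Each $E_a$ has bounded norm and $O(n)$ nonzero entries. Each matrix position is used by boundedly many $a$. By (9) and Cauchy–Schwarz,
$$
\sum_a|\partial_aY|^2\le Cn^{-2}\|R\|_{\mathrm{HS}}^2\le C\eta^{-2}n^{-1}.
$$

*Concentration.* Let $Y_a$ be $Y$ with $\xi_a$ replaced by an independent copy $\xi_a'$. Put $y_a=n^{-1/2}|\xi_a-\xi_a'|$ and $\Gamma=\sum_ay_a^{2+\gamma}$. By (9),
$$
|Y-Y_a|\le\sqrt n\,|\partial_aY|\,y_a+C\eta^{-2}\min(y_a,y_a^2).
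$$
Therefore
$$
\sum_a(Y-Y_a)^2\le C\eta^{-4}\big(\Gamma^{2/(2+\gamma)}+\Gamma\big).
$$
For the stated values of $q$, Minkowski's inequality gives $\|\Gamma\|_{q/2}\le C_qn^{-\gamma/2}$. The moment Efron–Stein inequality [7, Theorem 2] states that
$$
\|Y-\mathbb EY\|_q\le C_q\Big\|\sum_a(Y-Y_a)^2\Big\|_{q/2}^{1/2}.
$$
Hence $\|Y-\mathbb EY\|_q\le C_q\eta^{-2}n^{-\gamma/6}$.

*Lindeberg replacement.* Replace the inputs one at a time by standard Gaussians, expanding to second order at $\xi_a=0$. By (9) the remainder is at most
$$
C\eta^{-3}\min(y^2,y^3)\le C\eta^{-3}y^{2+\gamma},\qquad y=n^{-1/2}|\xi_a|.
$$
So $\mathbb EY$ changes in total by $O(\eta^{-3}n^{-\gamma/2})$.

*The Gaussian case.* A Gaussian symmetric Toeplitz matrix can be realized as $(T+T^*)/\sqrt2$ plus a scalar matrix of $L^2$ norm $O(n^{-1/2})$, where $T$ is Gaussian non-symmetric Toeplitz. Also $X^-$ has the same law as $X$. By (1) and (10), it therefore suffices to prove
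$$
|\mathbb EH_\eta(\tilde\ell(T))-H_\eta(\tilde\ell(t))|\le C\eta^{-1}n^{-1/20}\tag{11}
$$
for every pencil $\tilde\ell$ in independent Gaussian non-symmetric Toeplitz matrices $T_i$.

Embed $T_i$ as the upper left corner of a $2n\times2n$ circulant with independent $N(0,1/n)$ coefficients. Its eigenvalues are
$$
d_i^{(n)}(j)=n^{-1/2}\sum_{k\bmod2n}\xi_{i,k}e^{-\mathrm i\pi jk/n}.
$$
On each of the ranges $0<j<n$ and $n<j<2n$, they are independent and distributed as the $d_i(j)$. In the Fourier basis, the projection onto the corner is $\chi(S_n)$, where $S_n$ is the cyclic shift on $\mathbb Z/2n\mathbb Z$. Thus
$$
\tilde\ell(T)\oplus0\cong\chi(S_n)\,\mathcal D_n\,\chi(S_n),\qquad\tilde\ell(t)\oplus0=\chi(S)\,\mathcal D\,\chi(S),
$$
where $\mathcal D_n$ and $\mathcal D$ are block diagonal with blocks $\tilde\ell(d^{(n)}(j))$ and $\tilde\ell(d(j))$. In both cases, adding the zero summand changes $H_\eta$ into $(H_\eta+\log\eta)/2$.

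Put $b=\lfloor n^{1/5}\rfloor$, and let $\chi_b$ be the Fejér mean of $\chi$ of degree $b$. Then $0\le\chi_b\le1$ and
$$
|\chi-\chi_b|(e^{\mathrm it})\le\frac{C}{1+b\operatorname{dist}(t,\pi\mathbb Z)}.
$$
So $(\chi-\chi_b)(S_n)$ and $(\chi-\chi_b)(S)$ have $L^4$ norm $O(b^{-1/4})$. In both models, replace $\chi$ by $\chi_b$ and replace the diagonal blocks of norm exceeding $b$ by zero. By Hölder's inequality and (10), this costs $O(\eta^{-1}b^{-1/4})$. The resulting operators $\mathcal K_n$ and $\mathcal K$ have norm at most $b$ and bandwidth at most $2b$.

By Jackson's theorem, there is a polynomial $\psi$ of degree at most $b^2$ with $|\psi-\varphi|\le C/(\eta b)$ on $[-b,b]$. In particular $|\psi|\le Cb/\eta$ there.

The $j$-th diagonal block of $\psi(\mathcal K_n^\#)$ depends only on the blocks of $\mathcal D_n$ within distance $3b^3$ of $j$. If $j$ is farther than this from $0$ and $n$ modulo $2n$, it has the same law as the $0$-th diagonal block of $\psi(\mathcal K^\#)$. The other $O(b^3)$ indices contribute $O(b^4/(\eta n))$ to the difference of expected traces. The total error is
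$$
O\big(\eta^{-1}(b^{-1/4}+b^4/n)\big),
$$
which proves (11). ∎

The Gaussian argument also applies to the trace of a monomial, with Hölder's inequality in place of (10). It shows that the limiting mixed moments are those of $x$. The limits in [2, 5] do not depend on the input laws, so $x$ realizes those joint limits.

## 4. Proof of Theorem 1

We follow Girko's Hermitization method; see [4]. Throughout, convergence is in probability under (M) and almost sure under (M∞).

**(a)** Fix $z\notin\operatorname{spec}P(0)$. Higman's linearization trick (compare [3]) repeatedly applies the identity
$$
\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}a+bc&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-c&1\end{pmatrix}=\begin{pmatrix}a&b\\-c&1\end{pmatrix}.
$$
It transforms $(P-z)\oplus I$ into a pencil $\ell$, with coefficients of some size $d'$. The triangular factors have determinant $1$. They also have $\Delta=1$, because each is unitarily conjugate to its inverse. Hence
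$$
\det\ell(X)=\det(P(X)-z),\qquad d'\log\Delta(\ell(x))=d\log\Delta(P(x)-z),
$$
and $\ell(0)$ is invertible.

Write $h_n(\eta)=H_\eta(\ell(X))$ and $h(\eta)=H_\eta(\ell(x))$, now allowing $\eta=0$. We must show that $h_n(0)\to h(0)$. By monotone convergence, $h(\eta)\downarrow h(0)$ as $\eta\downarrow0$.

Take $\eta_n=n^{-\gamma/200}$. Proposition 6, together with the Borel–Cantelli lemma under (M∞), gives
$$
h_n(\eta_n)\to h(0),\qquad h_n(\eta_n^2)\to h(0).\tag{12}
$$
If $h(0)=-\infty$ we are done, since $h_n(0)\le h_n(\eta_n)$. Assume therefore that $h(0)$ is finite.

The function $t\mapsto h_n(e^t)$ is increasing and convex, because this is true of $t\mapsto\log(s^2+e^{2t})$. So for every fixed $A>2$, (12) gives
$$
0\le h_n(\eta_n^2)-h_n(\eta_n^A)\le(A-2)\big(h_n(\eta_n)-h_n(\eta_n^2)\big)\to0.
$$
By Theorem 2 with $D=2$, almost surely $\|\ell(X)^{-1}\|\le n^C$ for all large $n$. For $A$ large enough,
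$$
0\le h_n(\eta_n^A)-h_n(0)\le\tfrac12\eta_n^{2A}n^{2C}\to0.
$$
This proves (a).

**(b)** Let $\mu_n=\mu_{P(X)}$ and $\mu=\mu_{P(x)}$. Let $U_n(z)=\int\log|z-\lambda|\,d\mu_n(\lambda)$, and define $U$ likewise from $\mu$. The function $U$ is finite Lebesgue-almost everywhere.

Under (M∞), part (a) and Fubini's theorem show that almost surely $U_n\to U$ almost everywhere. Under (M), every subsequence has a further subsequence along which this holds. So it suffices to show that $U_n\to U$ almost everywhere implies $\mu_n\to\mu$.

Put $c_n=\int\log(1+|\lambda|)\,d\mu_n$. On any fixed disc, the functions
$$
z\mapsto\log\frac{|z-\lambda|}{1+|\lambda|}
$$
are bounded in $L^2$, uniformly in $\lambda$. Hence $U_n-c_n$ is bounded in $L^2_{\rm loc}$. If $c_n\to\infty$ along a subsequence, then $|U_n-c_n|\to\infty$ almost everywhere along it, contradicting Fatou's lemma. So $c_n$ is bounded, $U_n$ is bounded in $L^2_{\rm loc}$, and $U_n\to U$ in $L^1_{\rm loc}$.

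Taking distributional Laplacians gives $\mu_n\to\mu$ vaguely. Since $\mu$ is a probability measure, the convergence is weak. ∎
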